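# METASTABILITY AND LOW LYING SPECTRA AT FIRST ORDER PHASE TRANSITIONS

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider Glauber dynamics for a finite range spin system on a torus of side $N$ in dimension $d\ge2$, at fixed temperature and within distance $O(1/N)$ of a point of phase coexistence. We assume that there are finitely many pure phases, that each is a factor of an i.i.d. field, and that interfaces have a cost of surface order. No symmetry, monotonicity or small parameter is needed. We prove that:

(i) Surface tensions exist and govern the large deviations of the partition of the torus into phases.

(ii) The $k$-th eigenvalue of the generator is $\exp(-(\Gamma_k+o(1))N^{d-1})$, where $\Gamma_k$ is the depth of the $k$-th well of the macroscopic free energy.

(iii) The indicator function of a non-degenerate well is asymptotically an eigenfunction, and the corresponding state decays exponentially.

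For two phases this gives the lifetime predicted by classical nucleation theory.

## 1. Introduction

Bovier, Eckhoff, Gayrard and Klein [BEGK] proved that the small eigenvalues of a reversible Markov chain are the inverse lifetimes of its metastable states. They require each such state to contain a single point which the chain finds quickly. This suits mean field models, once these are reduced to their order parameter, and lattice models in the limit of zero temperature [BM]. It fails for a short range system at fixed temperature near a first order transition. There the time to find a given configuration is exponential in the volume, while lifetimes are only exponential in the surface.

For such systems thermodynamics predicts that the metastable states are the wells of a free energy made of surface tensions and bulk terms, and that the depth of a well is the logarithm of its lifetime. A proof has to construct the surface tensions. It also has to exclude bottlenecks that the order parameter does not see.

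The sharp dynamical results that we know in the literature concern the planar Ising model. The rate of the spectral gap with free boundary conditions was found in [Ma1, CGMS]. Schonmann and Shlosman [SS] expressed the lifetime in a weak field through the critical Wulff droplet, and the exponential law in a finite box is due to [GMV]. In higher dimensions, [BGW] bounds the lifetime from above for dilute Ising models, and [T, BCT] give bounds of the form $e^{cN^{d-1}}$ for Ising and Potts models. On the static side, the Wulff construction is known for Ising and Potts models [DKS, Bo1, CP1, CP2] and for a low temperature model with two asymmetric phases [BP].

In this paper we prove the thermodynamic prediction for the whole low lying spectrum, in every dimension, under two qualitative assumptions on the equilibrium states.

Let $S$ be a finite set and $\Phi$ a real function on $S^{\{0,1\}^d}$. On $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$ put
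$$U_N(\sigma)=\sum_x\Phi(\theta_x\sigma),\qquad \mu_N=Z_N^{-1}e^{-U_N},$$
where $\theta_x$ is the shift. The temperature is included in $\Phi$. Every periodic finite range interaction takes this form when sites are grouped into blocks. Given a second function $V$ on $S^{\{0,1\}^d}$, such as a field or a change of temperature, let
$$\mathbb Q_N(\sigma)\propto\exp\Big(-U_N(\sigma)-\frac1N\sum_xV(\theta_x\sigma)\Big).\tag{1.1}$$
A *Glauber dynamics* is a continuous time chain $(\sigma_t)$, reversible for $\mathbb Q_N$, whose moves are the changes of one spin, with rates between two positive constants. The eigenvalues of minus its generator are $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$, with orthonormal eigenfunctions $\phi_k$.

Suppose that $\Phi$ has finitely many ergodic Gibbs measures $\mu^1,\dots,\mu^q$ on $\mathbb Z^d$, the *phases*. They are linearly independent, so there is a local function $\chi$ with values in $\mathbb R^q$ such that $\mu^i(\chi)=e_i$, the $i$-th unit vector. The *profile* of $\sigma$ is
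$$u_N(y)=\chi(\theta_{\lfloor Ny\rfloor}\sigma),\qquad y\in\mathbb T=(\mathbb R/\mathbb Z)^d .$$
It lies in the closed ball $\mathcal X$ of radius $\|\chi\|_\infty$ in $L^\infty(\mathbb T,\mathbb R^q)$. We give $\mathcal X$ the weak\* topology, which is compact and metrizable. A *partition* is a profile with values in $\{e_1,\dots,e_q\}$. We identify $e_i$ with the label $i$ and write $E_i=\{u=e_i\}$. The *perimeter* of a partition is its total variation $|Du|(\mathbb T)$. On partitions the topology is that of $L^1$.

**Definition 1.1** *An interaction $\Phi$ with finitely many phases is* regular *if the following hold.*

*(A) Each phase is a factor of an i.i.d. field. That is, it is the law of $(\psi(\theta_x\omega))_{x\in\mathbb Z^d}$ for some i.i.d. field $\omega$ and some measurable $\psi$.*

*(B) For every $K$ there is $a$ such that every $u\in\mathcal X$ which is not a partition of perimeter at most $a$ has a neighbourhood $\mathcal U$ with $\mu_N(u_N\in\mathcal U)\le e^{-KN^{d-1}}$ for large $N$.*

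Condition (A) involves no rate of mixing. Condition (B) is the tightness estimate from which the $L^1$ theory of phase coexistence starts [BIV]. In Section 7 we check both for three families:

- the Ising model in $d\ge3$ at every subcritical temperature;
- ferromagnetic nearest neighbour models at low temperature, with no symmetry between the phases;
- the Potts model with many colours at its transition point.

**Definition 1.2** *Let $I:\mathcal X\to\mathbb R\cup\{\infty\}$ be lower semicontinuous and $\gamma>0$. A* $\gamma$-well with bottom $a$ *is a connected component $C$ of $\{I\le a+\gamma\}$ such that $\min_CI=a$. We set $\Gamma_0=\infty$ and*
$$\Gamma_k=\inf\{\gamma>0:\ \text{there are at most }k\text{ distinct }\gamma\text{-wells}\},\qquad k\ge1.$$

These are the critical depths familiar from finite energy landscapes; see [HS] for $k=1$.

Given functions $\tau_{ij}$ on the unit sphere, define for partitions of finite perimeter
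$$\mathcal F(u)=\sum_{i<j}\int_{\partial^*E_i\cap\partial^*E_j}\tau_{ij}(n)\,d\mathcal H^{d-1}+\sum_i\mu^i(V)\,|E_i|.\tag{1.2}$$
Here $\partial^*$ is the reduced boundary and the normal $n$ points from $E_i$ to $E_j$. For all other profiles put $\mathcal F=\infty$.

**Theorem 1.3** *Let $d\ge2$ and let $\Phi$ be regular. There are Lipschitz functions $\tau_{ij}$, depending only on $\Phi$, such that the following hold for every $V$ and every Glauber dynamics. Wells and depths are those of $\mathcal F$.*

*(i) $\mathcal F$ is lower semicontinuous. Under $\mathbb Q_N$ the profile satisfies the large deviation principle with speed $N^{d-1}$ and rate function $\mathcal F-\min\mathcal F$.*

*(ii) For every $k\ge1$,*
$$\lim_{N\to\infty}N^{1-d}\ln\lambda_k=-\Gamma_k.\tag{1.3}$$

*(iii) Suppose that $\Gamma_{k-1}>\Gamma_k>\gamma>\Gamma_{k+1}$ and that the $\gamma$-wells have distinct bottoms. Exactly one of these bottoms is not the bottom of a $\gamma'$-well for any $\gamma'>\Gamma_k$. The corresponding $\gamma$-well has a neighbourhood $\mathcal A$ such that, with $A=\{u_N\in\mathcal A\}$ and a suitable sign of $\phi_k$,*
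$$\big\|\phi_k-\mathbb Q_N(A)^{-1/2}1_A\big\|_{L^2(\mathbb Q_N)}\to0,\qquad \sup_{t\ge0}\big|\mathbb P_{\mathbb Q_N(\cdot|A)}[\sigma_{t/\lambda_k}\in A]-e^{-t}\big|\to0 .$$

**Corollary 1.4** *Let $q=2$ and $\Delta=\mu^2(V)-\mu^1(V)$, and let $W=\{x:x\cdot n\le\tau_{12}(n)\text{ for all }n\}$ be the Wulff shape. There is $\Delta_0=\Delta_0(\Phi)>0$ such that for $\Delta\ge\Delta_0$*
$$\Gamma_1=|W|\Big(\frac{d-1}{\Delta}\Big)^{d-1}>\Gamma_2 .\tag{1.4}$$
*Assertion (iii) then applies, with $k=1$, to the well of the pure phase 2.*

The constant in (1.4) is the free energy of the critical droplet $\frac{d-1}\Delta W$. The condition on $\Delta$ says that this droplet is small compared with the torus.

**Remark:** Since $\min\mathbb Q_N\ge e^{-CN^d}$, the mixing time is $\exp((\Gamma_1+o(1))N^{d-1})$. For the Glauber dynamics of the Potts model at its transition point, this replaces the surface order bounds of [BCT] by a limit.

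**Remark:** Assertions (ii) and (iii) also hold in a cube with arbitrary boundary conditions, in terms of the corresponding rate function (Theorem 5.1). For the Ising model with plus, free or mixed boundary conditions, that function is given in [CP1, CP2].

**Remark:** Unlike [BEGK], we do not obtain prefactors. When $\Gamma_1=0$ we get only $\lambda_1\ge e^{-o(N^{d-1})}$, and much more is known for the planar Ising model with plus boundary conditions [GG].

The proof rests on two facts. First, at surface order Glauber dynamics is as fast as any reversible dynamics that changes $o(N^d)$ spins at once. Second, two states of subextensive relative entropy with the same partition can be coupled so that they differ at $o(N^d)$ sites. The second fact is an inhomogeneous form of Ornstein's theorem that Bernoulli processes are finitely determined [O], and we derive it from Marton's inequality [Mr]. Together they exclude hidden bottlenecks. The second also leads to a cell formula for the surface tension, in the spirit of homogenization [AB].

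Sections 2 and 3 establish these two facts. Section 4 constructs the surface tension and proves (i). Section 5 proves (ii) and (iii), and Section 6 proves the corollary. Section 7 treats the examples.

## 2. Notation, grids and long moves

We write $s=N^{d-1}$. Constants $C$ do not depend on $N$ or on the mesh $L$ below. Distances between sites are taken in the maximum norm.

In Sections 2 and 5 we allow more general measures $\mathbb Q_N\propto\exp(-U_N-\sum_xR_{N,x})$, where $R_{N,x}$ depends on the spins in $x+\{0,1\}^d$ and
$$\|R_{N,x}\|_\infty\le C,\qquad\sum_x\|R_{N,x}\|_\infty\le Cs.\tag{2.1}$$
This includes (1.1), and also cubes with any boundary condition. We have $e^{-Cs}\le\mathbb Q_N/\mu_N\le e^{Cs}$, and changing one spin changes $\mathbb Q_N(\sigma)$ by a bounded factor. The Dirichlet form of the dynamics is denoted by $\mathcal E$.

We write $\mathsf H$ for Shannon entropy and $\mathsf D$ for relative entropy. The distance $\mathsf T(\nu,\nu')$ is the least expected number of differing coordinates in a coupling of $\nu$ and $\nu'$. Marton's inequality [Mr] states that, for a product measure $\rho$ with $n$ factors,
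$$\mathsf T(\nu,\rho)\le\sqrt{n\,\mathsf D(\nu|\rho)/2}.\tag{2.2}$$
If two random elements $X,Y$ of $S^n$ differ in $m$ coordinates on average, Fano's inequality gives
$$\mathsf H(X|Y)\le C\sqrt{nm},\qquad\text{hence}\qquad|\mathsf H(X)-\mathsf H(Y)|\le C\sqrt{nm}.\tag{2.3}$$

For a box $Q=\prod[a_k,b_k]$ let $Q^\circ=\prod(a_k,b_k)$, $\partial Q=Q\setminus Q^\circ$ and $\partial^-Q=\prod[a_k,b_k)\setminus Q^\circ$. The energy of $Q$ is the sum of $\Phi$ over the unit cubes in $Q$. Given spins $\xi$ on $\partial Q$, it defines a partition function $Z_Q(\xi)$ and a Gibbs measure $\mu_Q^\xi$ on $S^{Q^\circ}$.

Let $L\le N/5$, $M=\lfloor N/L\rfloor$ and $z\in\mathbb T_N$. The *grid* of mesh $L$ and origin $z$ is
$$\Sigma=\{x:\ x_k-z_k\in\{0,L,\dots,(M-1)L\}\text{ for some }k\},\qquad|\Sigma|\le dMs .$$
It cuts the torus into $M^d$ boxes, the *cells*, and the sets $\partial^-Q$ partition $\Sigma$. The cells that come last in some direction are called *seam cells*. There are at most $dM^{d-1}$ of them, with sides in $[L,2L]$. All other cells are translates of $Q_L=[0,L]^d$.

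Given $\sigma_\Sigma$, the interiors of the cells are independent. In each cell the spectral gap is at least $e^{-CL^{d-1}}$ for every boundary condition. This is the standard bound from canonical paths that change the spins in lexicographic order [Ma2]. By tensorization, $\bar f=\mathbb Q_N(f|\sigma_\Sigma)$ satisfies
$$\mathbb Q_N[(f-\bar f)^2]\le e^{CL^{d-1}}\mathcal E(f).\tag{2.4}$$

**Proposition 2.1** *For every $\delta>0$ there is $\epsilon>0$ such that the following holds for large $N$. Let $\pi$ be a positive measure on pairs $(\sigma,\sigma')$ that differ at no more than $\epsilon N^d$ sites, with both marginals at most $\mathbb Q_N$. Then for all $f$*
$$\pi[(f(\sigma)-f(\sigma'))^2]\le e^{\delta s}\mathcal E(f).$$

**Proof:** Take $L=\lfloor N/M\rfloor$, with $M$ fixed and so large that the factor in (2.4) is at most $e^{\delta s/2}$. By averaging over $z$, for each pair there is an origin such that the pair differs at no more than $m=\epsilon|\Sigma|$ sites of $\Sigma$. At the price of a factor $N^d$ we may assume that this origin is the same for all pairs.

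Give $S$ the structure of an abelian group. Let $\mathcal B$ be the set of configurations that vanish outside at most $m$ sites of $\Sigma$. Since $\bar f$ depends only on $\sigma_\Sigma$,
$$\pi[(f(\sigma)-f(\sigma'))^2]\le6\,\mathbb Q_N[(f-\bar f)^2]+3\sum_{a\in\mathcal B}\mathbb Q_N[(\bar f(\sigma+a)-\bar f(\sigma))^2].$$
In a term of the last sum write $\bar f=f-(f-\bar f)$, and pass from $\sigma$ to $\sigma+a$ one spin at a time. We have $\mathbb Q_N(\sigma)\le e^{Cm}\mathbb Q_N(\sigma+a')$ for all $a'\in\mathcal B$. So the term is at most
$$Ce^{Cm}\big(m^2\mathcal E(f)+\mathbb Q_N[(f-\bar f)^2]\big).$$
Finally $\ln|\mathcal B|+Cm\le C\sqrt\epsilon\,Ms$, which is at most $\delta s/4$ for small $\epsilon$. ♦

The same grid shows that very unlikely sets are not traps.

**Lemma 2.2** *For every $\delta>0$ there is $K$ such that, for large $N$, all $f$ and all sets $A$ with $\mathbb Q_N(A)\le e^{-Ks}$,*
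$$\mathbb Q_N[f^21_A]\le\tfrac12\mathbb Q_N[f^2]+e^{\delta s}\mathcal E(f).$$

**Proof:** Every configuration on $\Sigma$ has probability at least $e^{-CMs}$. Hence $\mathbb Q_N(A|\sigma_\Sigma)\le1/4$ if $K$ is large. Now use $f^2\le2\bar f^2+2(f-\bar f)^2$, Jensen's inequality and (2.4). ♦

## 3. Rigidity of the phases

In this section we show that a partition determines the microscopic state up to $o(N^d)$ spins. All sequences may be indexed by a subsequence of the integers. For a probability measure $\nu_N$ on $S^{\mathbb T_N}$ and a set $E\subset\mathbb T$ with $|E|>0$, let $\nu_N^E$ be the law of $\theta_{\lfloor Ny\rfloor}\sigma$, where $\sigma\sim\nu_N$ and $y$ is uniform in $E$.

**Lemma 3.1** *If $\mathsf D(\nu_N|\mu_N)=o(N^d)$, then every local limit of $\nu_N^E$ is a convex combination of the phases.*

**Proof:** Fix $L$ and take a grid of mesh $L$. Let $\sigma\sim\nu_N$. Let $\sigma^*$ agree with $\sigma$ on $\Sigma$ and have conditional law $\bigotimes_Q\mu_Q^\sigma$ given $\sigma_\Sigma$. Apply (2.2) conditionally on $\sigma_\Sigma$, with the cells as coordinates. This couples $\sigma$ and $\sigma^*$ so that, uniformly in the origin,
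$$\mathbb E\,\#\{Q:\sigma_Q\ne\sigma_Q^*\}\le\sqrt{M^d\,\mathsf D(\nu_N|\mu_N)}=o(N^d).\tag{3.1}$$
Let $g$ be a function of the spins in $Q_L$. Averaging (3.1) over the origin gives
$$\sum_x\big|\nu_N\big[(g-\mu_{Q_L}^{\,\cdot}(g))\circ\theta_x\big]\big|=o(N^d).$$
So under any limit, the conditional law of $Q_L^\circ$ given $\partial Q_L$ is the Gibbs kernel, for every $L$. The limit is translation invariant, because translations act continuously on $1_E\in L^1$. It is therefore a translation invariant Gibbs measure, and hence a mixture of the ergodic ones. ♦

We say that $(\nu_N)$ *realizes* the partition $u$ if $\mathsf D(\nu_N|\mu_N)=o(N^d)$ and $u_N\to u$ in $\nu_N$-probability.

Let $\eta=(\eta^1,\dots,\eta^q)$ consist of independent samples of the phases. By (A), $\eta$ is a factor of one i.i.d. field $\omega$. By martingale convergence, for each $b$ there is an *approximant of radius $b$*. This is a field $\tilde\eta$ whose value at $x$ is a fixed function of the variables $\omega$ in $x+[-b,b]^d$, and which satisfies
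$$\varepsilon_b:=\mathbb P[\tilde\eta_0\ne\eta_0]\to0\qquad(b\to\infty).$$

**Theorem 3.2** *If $(\nu_N)$ and $(\nu'_N)$ realize the same partition, then $\mathsf T(\nu_N,\nu_N')=o(N^d)$.*

**Proof:** Put $g_i(\xi)=L^{-d}\,\mathsf T(\mu_{Q_L}^\xi,\mu^i|_{Q_L^\circ})$. We first show that
$$\mu^i(g_i)\to0\qquad(L\to\infty).\tag{3.2}$$
The mutual information of $\omega$ and $\eta^i_{\partial Q_L}$ is at most $CL^{d-1}$. Consider the law of $\omega$ on the $b$-neighbourhood of $Q_L$. By (2.2), conditioning on $\eta^i_{\partial Q_L}$ moves this law by at most $C_bL^{d-1/2}$ in the distance $\mathsf T$, on average. The same then holds for the law of $\tilde\eta^i$ on $Q_L^\circ$. The conditional law of $\eta^i$ on $Q_L^\circ$ is the Gibbs kernel. So the triangle inequality gives $\mu^i(g_i)\le2\varepsilon_b+C_bL^{-1/2}$, which proves (3.2).

Now fix $L$. By (3.1) we may replace both measures by their resampled versions, with an error $o(N^d)$. Sample the two grid configurations $\xi,\xi'$ independently, and couple the interiors optimally, cell by cell. The grid and the seam cells contain at most $CN^d/L+o(N^d)$ sites. Any other cell contributes at most $L^d(g_i(\xi)+g_i(\xi'))$, with $g_i$ evaluated on that cell, and we are free to choose $i$. Averaging over the origin, we obtain
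$$N^{-d}\,\mathsf T(\nu_N,\nu_N')\le\frac CL+\sum_i|E_i|\big(\nu_N^{E_i}(g_i)+\nu_N'^{\,E_i}(g_i)\big)+o(1).$$
If $|E_i|>0$, then $\nu_N^{E_i}(\chi)\to e_i$, so $\nu_N^{E_i}\to\mu^i$ by Lemma 3.1. The same is true of $\nu'_N$. Let $N\to\infty$ and then $L\to\infty$, using (3.2). ♦

## 4. The surface tension

In this section we prove Theorem 1.3(i). Add a constant to $\Phi$ so that its pressure vanishes. Then $|\ln Z_N|\le Cs$, and by the variational principle $\mu^i(\Phi)$ equals the specific entropy of $\mu^i$. Put
$$F_N(\nu)=\nu(U_N)-\mathsf H(\nu)=\mathsf D(\nu|\mu_N)-\ln Z_N .$$
For every grid, the finite volume variational principle gives
$$F_N(\nu)\ge-\sum_Q\nu[\ln Z_Q]-\mathsf H(\nu|_\Sigma),\tag{4.1}$$
with equality if the cells are filled independently according to their Gibbs kernels.

For a labelling $w$ of sites by $1,\dots,q$, let $\eta^w_x=\eta_x^{w(x)}$. Let $Q\subset\mathbb Z^d$ be a box with sides in $[L,2L]$, and tile space by its translates. Let $T_Q$ be the union of the sets $\partial^-Q'$ over the tiles $Q'$ that precede $Q$ lexicographically. For a labelling $w$ of $\partial Q$, the *cell free energy* is
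$$\varphi(Q,w)=-\mathbb E\ln Z_Q(\eta^w)-\mathsf H(\eta^w_{\partial^-Q}\,|\,\eta_{T_Q}).\tag{4.2}$$
Cells of the torus are unrolled into $\mathbb Z^d$ for this definition. The *core* of a face of $Q$ is the set of its sites at distance more than $\sqrt L$ from the other faces.

**Lemma 4.1** *(i) We have $\varphi(Q,w)=0$ for constant $w$, and*
$$|\varphi(Q,w)-\varphi(Q,w')|\le C\,\#\{x\in\partial Q:w(x)\ne w'(x)\}.$$

*(ii) Let $G$ be the union of the cores contained in $\partial^-Q$. Uniformly in $Q$, $w$ and sets $T$ at distance at least $\sqrt L$ from $G$,*
$$\mathsf H(\eta^w_{\partial^-Q})-\mathsf H(\eta^w_{\partial^-Q}\,|\,\eta_T)=o(L^{d-1}).$$
*In particular this holds for $T=T_Q$.*

**Proof:** (i) Let $w\equiv i$, and let $v$ be the number of unit cubes in $Q$. The first term of (4.2) is $v\mu^i(\Phi)-\mathsf H(\eta^i_{Q^\circ}|\eta^i_{\partial Q})$. The entropy in the second term is the entropy per tile of $\eta^i$ on the boundaries of the tiles. By the Markov property the two entropies add up to $v$ times the specific entropy, so $\varphi=0$. Changing one label changes each term of (4.2) by a bounded amount.

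(ii) The set $\partial^-Q\setminus G$ has $o(L^{d-1})$ sites. So it suffices to bound the mutual information of $\eta_G$ and $\eta_T$. Let $G'$ be the set of sites at distance exactly $\lfloor\sqrt L/2\rfloor$ from $G$, so that $|G'|\le CL^{d-1}$. By the Markov property, replacing $T$ by $G'$ can only increase the mutual information. For the approximant of radius $b=\lfloor\sqrt L/5\rfloor$, the vectors $\tilde\eta_G$ and $\tilde\eta_{G'}$ are independent. By (2.3), the mutual information is therefore at most
$$\mathsf H(\eta_G|\tilde\eta_G)+\mathsf H(\eta_{G'}|\tilde\eta_{G'})\le C\sqrt{\varepsilon_b}\,L^{d-1}.\qquad♦$$

Let $w^{ij}_{n,t}(x)$ equal $i$ if $x\cdot n<t$, and $j$ otherwise. Define
$$\tau^L_{ij}(n)=L^{-d}\int_{\mathbb R}\varphi(Q_L,w^{ij}_{n,t})\,dt.\tag{4.3}$$
By Lemma 4.1(i) these functions are bounded and Lipschitz, uniformly in $L$. Also $\tau^L_{ij}(n)=\tau^L_{ji}(-n)$. We let $(\tau_{ij})$ be a uniform limit along a subsequence $L\to\infty$. Write $\mathcal S_L(u)$ and $\mathcal S(u)$ for the surface term of (1.2), formed with $\tau^L$ and $\tau$ respectively.

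Fix a partition $u$ of finite perimeter. Choose the origin $z$ of the grid uniformly at random. Independently, choose $y_0$ uniformly in $[0,1)^d$, and put $w(x)=u((x+y_0)/N)$.

**Lemma 4.2** *As $\epsilon=L/N\to0$, uniformly in $L$,*
$$s^{-1}\,\mathbb E\sum_Q\varphi(Q,w)=\mathcal S_L(u)+o(1).$$

**Proof:** Regard labels as unit vectors. For every vector $c$,
$$|\varphi(Q,w)-\varphi(Q,w')|\le C\,\#\{x\in\partial Q:w(x)-w'(x)\ne c\}.$$
For $c=0$ this is Lemma 4.1(i). For $c\ne0$, both $w$ and $w'$ are constant on the set $\{w-w'=c\}$, and we compare each of them with its constant.

Put $\psi_u(y)=L^{1-d}\varphi(Q_L,u(y+\cdot/N))$. Apply the last bound with $c=(u-u')(y)$, and use the translation estimate for functions of bounded variation. For any two partitions and any Borel set $B$, this gives
$$\epsilon^{-1}\int_B|\psi_u-\psi_{u'}|\le C\,|D(u-u')|(B_\epsilon),\tag{4.4}$$
where $B_\epsilon$ is the $C\epsilon$-neighbourhood of $B$.

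The same bound, with $u'$ constant, holds for the shapes of the seam cells. It shows that these cells contribute $O(\epsilon)$ in total. The other cells contribute $(1+O(\epsilon))\,\epsilon^{-1}\int_{\mathbb T}\psi_u$.

Suppose that, near a small ball $B$, the partition $u'$ takes the values $i$ and $j$ on the two sides of a $C^1$ graph $J$. On the scale $\epsilon$, the graph is within $o(\epsilon)$ of its tangent plane. Integrating first across $J$, and using Lemma 4.1(i) and (4.3), we get
$$\epsilon^{-1}\int_B\psi_{u'}=\int_{J\cap B}\tau_{ij}^L(n)\,d\mathcal H^{d-1}+o(1),\tag{4.5}$$
provided that $\mathcal H^{d-1}(J\cap\partial B)=0$.

The jump set of $u$ is rectifiable [AFP, Chapters 3 and 4]. So at $|Du|$-almost every point $y$ there is such a $u'$ with
$$|D(u-u')|(B(y,r))=o\big(|Du|(B(y,r))\big)\qquad(r\to0).$$
Given $\delta>0$, the Vitali–Besicovitch theorem provides finitely many disjoint closed balls, with negligible boundaries, which carry all but $\delta$ of $|Du|$ and on which this ratio is at most $\delta$. Use (4.4) and (4.5) in each ball, and use (4.4) with constant $u'$ outside the balls. This yields
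$$\Big|\epsilon^{-1}\int_{\mathbb T}\psi_u-\mathcal S_L(u)\Big|\le C\delta\,(1+|Du|(\mathbb T))+o(1).\qquad♦$$

A microscopic mesh gives an upper bound on the free energy, and a macroscopic mesh gives a lower bound.

**Proposition 4.3** *(i) For each large $L$ there is a sequence $(\nu_N^L)$, defined for all large $N$, which realizes $u$ and satisfies*
$$\limsup_N s^{-1}F_N(\nu^L_N)\le\mathcal S_L(u)+o_L(1).$$
*Here $o_L(1)\to0$ as $L\to\infty$.*

*(ii) For each $\delta>0$ there is $M$ such that every sequence $(\nu_N)$ realizing $u$ satisfies*
$$\liminf_N\big(s^{-1}F_N(\nu_N)-\mathcal S_{\lfloor N/M\rfloor}(u)\big)\ge-\delta.$$

**Proof:** (i) Given $z$ and $y_0$, identify $\mathbb T_N$ with $z+[0,N)^d$. Put $\eta^w$ on $\Sigma$ and fill the cells by their Gibbs kernels. Then (4.1) is an equality. We compare its right side with $\sum_Q\varphi(Q,w)$.

Expand $\mathsf H(\eta^w_\Sigma)$ by the chain rule over the sets $\partial^-Q$. Take the ordinary cells first, in lexicographic order, and the seam cells last. For an ordinary cell, the resulting term is at least the entropy in (4.2), since conditioning reduces entropy. For a seam cell the same holds up to $o(L^{d-1})$, by Lemma 4.1(ii) with $T=\Sigma\setminus\partial^-Q$.

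For an ordinary cell, the mean of $\ln Z_Q$ is exactly the one in (4.2). In a seam cell, some faces are read from the opposite side of the fundamental domain. Discard the sites outside the cores, and replace $\eta$ by its approximant of radius $\lfloor\sqrt L/5\rfloor$. This changes the mean of $\ln Z_Q$ by $o(L^{d-1})$. The cores are now independent, so by stationarity their joint law is the same as for the unrolled cell.

Thus errors arise only in the seam cells, and the free energy is at most $\sum_Q\varphi(Q,w)+o_L(1)s$. Let $\nu_N^L$ be the average of these measures over $z$ and $y_0$. The bound follows from the convexity of $F_N$ and Lemma 4.2. In particular $\mathsf D(\nu_N^L|\mu_N)=O(s)$.

By the Markov property, an ordinary cell on which $w\equiv i$ may be filled with $\eta^i$ itself. The expected number of other cells is $O(s)$ for fixed $L$. So the configuration equals $\eta^w$ outside $o(N^d)$ sites on average. By the ergodic theorem the profile of $\eta^i$ tends to the constant $e_i$. Hence $u_N\to u$ in probability.

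(ii) Put $L=\lfloor N/M\rfloor$, with $M$ fixed and so large that the error in Lemma 4.2 is at most $\delta$. Let $\hat\eta$ be the approximant of radius $\lfloor\sqrt L/5\rfloor$, computed from i.i.d. variables on the torus. Let $\bar w(x)$ be a most likely value of $w(x)$. Then $\mathbb E\,\#\{w\ne\bar w\}=o(N^d)$.

The law of $\hat\eta^{\bar w}$ is within $o(N^d)$, in the distance $\mathsf T$, of the states constructed in (i) with any fixed mesh. By Theorem 3.2 it is therefore within $o(N^d)$ of $\nu_N$. Take such a coupling with $\sigma\sim\nu_N$, and choose $z,y_0$ independently of it. Since $M$ is fixed, $\sigma$ and $\hat\eta^w$ differ on average at $o(s)$ sites of $\Sigma$. On each cell, $\hat\eta$ can in turn be coupled with $\eta$ with an error probability $o(1)$ per site.

By (4.1) and the subadditivity of entropy,
$$F_N(\nu_N)\ge\sum_Q\big(-\nu_N[\ln Z_Q]-\mathsf H(\nu_N|_{\partial^-Q})\big).$$
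Average over $z$ and $y_0$. In each of the $M^d$ terms we may replace $\sigma$ by $\eta^w$ with an error $o(s)$, by (2.3) and because $\ln Z_Q$ is Lipschitz in the boundary spins. By Lemma 4.1(ii) the result is $\mathbb E\sum_Q\varphi(Q,w)-o(s)$. Lemma 4.2 completes the proof. ♦

**Proof of Theorem 1.3(i):** Apply part (ii) of the proposition to the sequence of part (i). Since $\lfloor N/M\rfloor$ runs through all large integers,
$$\limsup_{L'}\mathcal S_{L'}(u)\le\mathcal S_L(u)+o_L(1)+\delta .$$
Hence $\mathcal S_L(u)$ converges, and its limit is $\mathcal S(u)$.

Put $Z_N(\mathcal U)=Z_N\,\mu_N(u_N\in\mathcal U)$. Apply the entropy inequality $\ln\mu(A)\ge-(\mathsf D(\nu|\mu)+\ln2)/\nu(A)$ to $\nu_N^L$, and let $L\to\infty$. For every neighbourhood $\mathcal U$ of $u$ we get
$$\liminf_Ns^{-1}\ln Z_N(\mathcal U)\ge-\mathcal S(u).\tag{4.6}$$
Conversely,
$$\inf_{\mathcal U\ni u}\limsup_Ns^{-1}\ln Z_N(\mathcal U)\le-\mathcal S(u).\tag{4.7}$$
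Otherwise we could condition $\mu_N$ on shrinking neighbourhoods $\mathcal U_N$ along a subsequence. This would give a sequence realizing $u$ with $F_N=-\ln Z_N(\mathcal U_N)\le(\mathcal S(u)-2\delta)s$ for some $\delta>0$, contrary to Proposition 4.3(ii).

If $u$ is not a partition of finite perimeter, then (4.7) holds with $\mathcal S(u)=\infty$, by (B). The bounds (4.6) and (4.7) imply that $\mathcal S$ is lower semicontinuous. Since $\mathcal X$ is compact, they prove the large deviation principle for $V=0$.

For general $V$, the local function $V-\sum_i\mu^i(V)\chi_i$ has mean zero in every phase. So the probability that its spatial average exceeds $\delta$, or is below $-\delta$, is eventually smaller than $e^{-Ks}$ for every $K$. Indeed, conditioning on one of these events would otherwise contradict Lemma 3.1. The perturbation in (1.1) may therefore be replaced by $s\sum_i\mu^i(V)\int u_{N,i}$, and Varadhan's lemma applies. ♦

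**Remark:** By (B) and (4.6), the perimeter is bounded on sublevel sets of $\mathcal S$. Replacing $u$ by $u(k\,\cdot)$ multiplies both $\mathcal S$ and the perimeter by $k$. So $\mathcal S(u)>0$ unless $u$ is constant. In particular $\Gamma_{q-1}>0$ when $V=0$.

## 5. Eigenvalues and eigenfunctions

We prove the remaining assertions of Theorem 1.3 in the following more general form.

**Theorem 5.1** *Let $\Phi$ be regular and let $\mathbb Q_N$ be as in (2.1). Suppose that, along some sequence of values of $N$, the profile satisfies a large deviation principle with speed $s$ and rate function $I$. Then assertions (ii) and (iii) of Theorem 1.3 hold along this sequence, with the wells and depths of $I$.*

By (B), $I$ is finite only on partitions. We identify a set $\mathcal A$ of profiles with the event $\{u_N\in\mathcal A\}$.

We need three properties of wells.

- Distinct $\gamma$-wells are disjoint. If two of them meet, one contains the other, which forces their bottoms to be equal.
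- If $I(u)<\infty$, the component of $u$ in $\{I\le I(u)+\gamma\}$ contains a $\gamma$-well. To find it, take a minimizer $m$ of $I$ on this compact component, and then the component of $m$ in $\{I\le I(m)+\gamma\}$.
- In the same way, for $\gamma'>\gamma$ each $\gamma'$-well contains a $\gamma$-well with the same bottom. So the number of $\gamma$-wells is non-increasing in $\gamma$.

**Lemma 5.2** *Each $\gamma$-well $C$ has arbitrarily small open neighbourhoods $\mathcal A$ such that $f_{\mathcal A}=\mathbb Q_N(\mathcal A)^{-1/2}1_{\mathcal A}$ satisfies $\mathcal E(f_{\mathcal A})\le e^{-\gamma s}$ for large $N$.*

**Proof:** Let $a$ be the bottom and $Y=\{I\le a+\gamma\}$. A component of the compact set $Y$ is the intersection of the relatively clopen sets containing it. Choose such a set $C'$ close to $C$, and a small $r$ with $3r<\operatorname{dist}(C',Y\setminus C')$. Let $\mathcal A$ be the open $2r$-neighbourhood of $C'$.

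For large $N$, a change of one spin can leave $\mathcal A$ only from the compact shell $\{r\le\operatorname{dist}(\cdot,C')\le3r\}$. On this shell $\min I>a+\gamma$, whereas $\mathbb Q_N(\mathcal A)\ge e^{-(a+o(1))s}$. ♦

The lower bound on the eigenvalues comes from the following capacity estimate. It says that there is no bottleneck among the configurations with nearly the same profile.

**Proposition 5.3** *Let $u$ be a partition and $\delta,K'>0$. For every sufficiently small ball $B$ around $u$, the following holds for large $N$. Let $A,A'\subset\{u_N\in B\}$ have probability at least $p\ge e^{-K's}$, and let $\min_Af-\max_{A'}f\ge t>0$. Then*
$$\mathcal E(f)>e^{-\delta s}\,p\,t^2 .$$

**Proof:** Let $\epsilon$ be given by Proposition 2.1 for $\delta/2$. If $B$ is small and $N$ is large, all such sets satisfy
$$\mathsf T\big(\mathbb Q_N(\cdot|A),\mathbb Q_N(\cdot|A')\big)\le\epsilon N^d/2.$$
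Otherwise shrinking balls would produce two sequences that realize $u$ and contradict Theorem 3.2.

So in some coupling the two configurations differ at no more than $\epsilon N^d$ sites with probability at least $1/2$. Restrict the coupling to this event and multiply it by $p$. Proposition 2.1 gives $pt^2/2\le e^{\delta s/2}\mathcal E(f)$. ♦

**Proof of (ii):** If $0<\gamma<\Gamma_k$, Lemma 5.2 gives $k+1$ test functions with disjoint supports. Hence $\lambda_k\le(k+1)e^{-\gamma s}$. If $\Gamma_k=0$ we use $\lambda_k\le CN^d$ instead.

Now let $\gamma>\Gamma_k$ and $0<\delta<1$. Choose a minimizer of $I$ in each $\gamma$-well, and call these points $m_1,\dots,m_l$, where $l\le k$. Take $K\ge\max I(m_i)$ as in Lemma 2.2, and put $K'=K+\gamma+2$.

Around each $u$ with $I(u)<\infty$ choose an open ball $B$ as in Proposition 5.3. Take it so small that $\mathbb Q_N(B)\le e^{-(I(u)-\delta)s}$ for large $N$. Cover $\{I\le K+1\}$ by finitely many of these balls with centres in this set, including the balls around the $m_i$. We call them *primary*. Add finitely many more, so as to cover $\{I\le K+1+\gamma\}$. Denote all the balls by $B_1,\dots,B_J$ and their centres by $v_1,\dots,v_J$.

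Let $c_j(f)$ be the midpoint of the interval of medians of $f$ under $\mathbb Q_N(\cdot|B_j)$. It is a continuous odd function of $f$. By the Borsuk–Ulam theorem, the span of $\phi_0,\dots,\phi_k$ contains a function $f\ne0$ with $c_j(f)=0$ for the balls around $m_1,\dots,m_l$. This $f$ is not constant, and we normalize it by $\mathcal E(f)=1$. Then $\lambda_k\ge1/\mathbb Q_N[f^2]$, and it remains to bound $\mathbb Q_N[f^2]$.

For $0\le a\le K'$ we have
$$\mathbb Q_N\big(B_j\cap\{(f-c_j)^2>e^{(a+\delta)s}\}\big)\le2e^{-as}.\tag{5.1}$$
Indeed, suppose that one of the two tails had probability greater than $e^{-as}$. The part of $B_j$ on the other side of the median, equality included, would have at least the same probability. Proposition 5.3 would then give $\mathcal E(f)>1$.

Let $G_j=B_j\cap\{(f-c_j)^2\le e^{(K'+\delta)s}\}$. Integrating (5.1) gives
$$\mathbb Q_N[(f-c_j)^21_{G_j}]\le(1+2K's)e^{\delta s}.\tag{5.2}$$

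Let $B_j$ be primary and put $a=I(v_j)+\gamma+\delta$. A connected subset of $\{I\le I(v_j)+\gamma\}$ joins $v_j$ to some $m_i$. So there is a chain of at most $J$ balls from $B_j$ to the ball around $m_i$, in which consecutive balls share a point of that subset. For large $N$ the intersection of two consecutive balls has probability greater than $4e^{-as}$. By (5.1), their medians differ by at most $2e^{(a+\delta)s/2}$. Therefore
$$c_j^2\,\mathbb Q_N(B_j)\le4J^2e^{(\gamma+3\delta)s}.\tag{5.3}$$

The complement of the union of the primary sets $G_j$ has probability at most $e^{-Ks}$ for large $N$. Apply Lemma 2.2 to it, and use (5.2) and (5.3) on the sets $G_j$. This gives $\mathbb Q_N[f^2]\le e^{(\gamma+4\delta)s}$. Let $\delta\downarrow0$ and $\gamma\downarrow\Gamma_k$. ♦

**Proof of (iii):** Let $\Gamma_k<\gamma'<\Gamma_{k-1}$. The number of $\gamma$-wells is $k+1$, and the number of $\gamma'$-wells is $k$. The minimizers of $I$ in a $\gamma'$-well lie in $\gamma$-wells with the same bottom, and hence in a single one. This matches the $\gamma'$-wells with all the $\gamma$-wells but one. The unmatched well does not depend on $\gamma'$, because the set of bottoms decreases as $\gamma'$ grows.

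For each of the two families choose disjoint neighbourhoods as in Lemma 5.2. Let $C$ be a well of either family, with bottom $a$. Only finitely many components of its sublevel set meet $\{I\le a\}$, since each such component contains a well. We can therefore take $\mathcal A$ so small that $I>a$ on $\overline{\mathcal A}\setminus C$. Then $\mathbb Q_N(\cdot|\mathcal A)$ concentrates near the minimizers of $I$ in $C$. It follows that the functions $f_{\mathcal A}$ of matched wells differ by $o(1)$ in $L^2$.

By (ii), $e^{-\gamma s}/\lambda_{k+1}\to0$. So the $k+1$ orthonormal functions of the $\gamma$-wells are within $o(1)$ of the span of $\phi_0,\dots,\phi_k$. Likewise, the $k$ functions of the $\gamma'$-wells are within $o(1)$ of the span of $\phi_0,\dots,\phi_{k-1}$. The function of the unmatched well is thus $\pm\phi_k+o(1)$.

Finally, if $P_t$ is the semigroup, then $\mathbb P_{\mathbb Q_N(\cdot|A)}[\sigma_t\in A]=\langle f_{\mathcal A},P_tf_{\mathcal A}\rangle$. Since $P_t$ is a contraction, this equals $e^{-\lambda_kt}+o(1)$ uniformly in $t$. ♦

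## 6. The critical droplet

Let $q=2$. Identify a partition with the set $E=E_1$, and write $P(E)=\mathcal S(u)$ and $\tau=\tau_{12}$. Up to a constant, which we drop,
$$\mathcal F(E)=P(E)-\Delta|E|.$$

Since $P$ is lower semicontinuous, the homogeneous extension of $\tau$ is convex, by the usual zigzag approximation [AB]. Moreover $\tau(n)+\tau(-n)>0$. Otherwise stacks of thin discs normal to $n$ would have $P$ bounded above and unbounded perimeter. So $W$ is a convex body with support function $\tau$. Adding a linear function to $\tau$ translates $W$ and does not change $P$. We may therefore assume that $\tau>0$.

Put $\alpha=1-1/d$ and $\kappa=d|W|^{1/d}$. We use two standard facts [Mg]. The first is $P(E\cup B)+P(E\cap B)\le P(E)+P(B)$. The second is the Wulff inequality $P(E)\ge\kappa|E|^\alpha$ in $\mathbb R^d$, with equality for dilates of $W$.

**Lemma 6.1** *There is $v_0>0$ such that $P(E)\ge\kappa|E|^\alpha$ for all $E\subset\mathbb T$ with $|E|\le v_0$.*

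**Proof:** Cutting the torus along well chosen coordinate hyperplanes increases $P(E)$ by at most $C|E|$. So $P(E)\ge\kappa|E|^\alpha-C|E|$. Suppose that the infimum $\kappa'$ of $P(E)/|E|^\alpha$ over $0<|E|\le v_0$ is less than $\kappa$. Then it is attained by some $E$, by compactness, and $\kappa'\ge\kappa/2$ if $v_0$ is small.

In each coordinate direction choose a slab of width $1/2$ containing at most half of $E$. Let $m(t)$ be the volume of $E$ in the concentric slab of width $t$. Splitting $E$ along the boundary of this slab gives, for almost every $t\le1/2$,
$$\kappa'|E|^\alpha+Cm'(t)\ge\kappa'\big(m(t)^\alpha+(|E|-m(t))^\alpha\big).$$
Hence $m'\ge c\,m^\alpha$ with $c>0$. For small $v_0$ this forces $m(1/4)=0$. So $E$ lifts to $\mathbb R^d$ without cutting, which contradicts the Wulff inequality. ♦

**Proof of Corollary 1.4:** The concave function $g(v)=\kappa v^\alpha-\Delta v$ is maximal at $v_c=|t_cW|$, where $t_c=(d-1)/\Delta$. Its maximum $\Gamma^*$ is the constant in (1.4). Fix $t_0$ such that $t_0W$ has diameter less than 1. Take $\Delta$ so large that $v_c\le v_0$ and $2t_c\le t_0$. Then $g(|t_0W|)\le0$.

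Let $\gamma<\Gamma^*$. By Lemma 6.1, the component of $\emptyset$ in $\{\mathcal F\le\gamma\}$ stays in $\{|E|<v_c\}$, where $\mathcal F\ge0$. It is thus a $\gamma$-well, and it does not contain the global minimizer $\mathbb T$. Hence $\Gamma_1\ge\Gamma^*$.

Now let $E$ be any set of finite perimeter. By averaging there is a point $y$ such that the sets $B_t=y+tW$ satisfy $r:=|B_{t_c}\setminus E|\le(1-|E|)v_c$. For $t\le t_0$,
$$\mathcal F(E\cup B_t)-\mathcal F(E)\le g(|B_t|)-g(|E\cap B_t|)\le g(r).\tag{6.1}$$
The first inequality follows from the two standard facts. For the second, put $\bar g(v)=g(\min(v,v_c))$. This function is non-decreasing and subadditive, and $g-\bar g$ is non-increasing. It remains to use $|E\cap B_t|\ge\min(|B_t|,v_c)-r$.

At $t=t_0$ the middle term of (6.1) is at most zero. We can therefore repeat the construction from a new centre whose critical droplet is already covered, so that $r=0$. After finitely many steps the torus is covered. Thus $E$ is joined to $\mathbb T$ by a path on which
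$$\mathcal F\le\mathcal F(E)+g\big((1-|E|)v_c\big)\le\mathcal F(E)+\Gamma^*.\tag{6.2}$$
So there is only one $\Gamma^*$-well, and $\Gamma_1=\Gamma^*$.

Alternatively, we can cut the torus and shrink $E$ by dilations. This joins $E$ to $\emptyset$ by a path on which $\mathcal F\le\mathcal F(E)+(C+\Delta)|E|$. Use this path when $|E|$ is small, and (6.2) otherwise. It follows that, for some $\gamma<\Gamma^*$, every $\gamma$-well contains $\emptyset$ or $\mathbb T$. Hence $\Gamma_2<\Gamma_1$. The two bottoms are $0$ and $-\Delta$, so assertion (iii) applies. ♦

## 7. Examples

We first derive (B) from a Peierls estimate, by the method of [BIV].

**Lemma 7.1** *There is $\epsilon_0=\epsilon_0(d)>0$ with the following property. Let $\Phi$ have finitely many phases, and let $\ell$ be a local function with values in $\{0,1,\dots,r\}$. Call $\ell(\theta_x\sigma)$ the label of $x$. Assume that:*

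*(a) nearest neighbours never carry two different non-zero labels;*

*(b) $\mu^i(\ell=i)>1/2$ for each phase $i$;*

*(c) $\mu_N(\text{all sites of }A\text{ have label }0)\le e^{Cs}\epsilon_0^{|A|}$ for all $A\subset\mathbb T_N$.*

*Then (B) holds.*

**Proof:** A *contour* is a connected component of the set of sites with label 0, where diagonal neighbours count as adjacent. The outer boundary of a contour $Y$ with $|Y|<\ln N$ is connected in the nearest neighbour sense [Ke, Lemma 2.23]. So it carries a single label. To *erase* $Y$ is to give this label to $Y$ and to the sites it encloses, at most $|Y|^d$ sites in all. Let $\ell_b$ be the labelling obtained by erasing the outermost among the contours with $|Y|<b$. For fixed $b$ it is given by a local function.

For $g\ge0$, expanding the product and using (c) gives
$$\mu_N\Big[\prod_{\text{contours }Y}e^{g(Y)}\Big]\le\exp\Big(Cs+\sum_{\text{connected }Y}(e^{g(Y)}-1)\epsilon_0^{|Y|}\Big).$$
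Use this with $g=|Y|\,1_{\{|Y|\ge\ln N\}}$, and with $g=(|Y|/\ln N)^d\,1_{\{b\le|Y|<\ln N\}}$. If $\epsilon_0$ is small, then under any $\nu_N\le e^{Ks}\mu_N$ the following hold with probability tending to one.

1. The contours with $|Y|\ge\ln N$ contain at most $(K+C)s$ sites.
2. For fixed $b$, the contours with $b\le|Y|<\ln N$ cover or enclose at most $2^{-b-1}N^d$ sites.

The restriction of $\mu^i$ to a cube of side $N$ is at most $e^{Cs}\mu_N$. The second statement, with $b=1$, therefore gives $\mu^i(\ell_b\ne\ell)\le1/4$ for all $b$. Hence
$$\mu^i(\ell_b=i)\ge1/4\qquad\text{for all }b.\tag{7.1}$$

Suppose that every neighbourhood of $u$ has probability greater than $e^{-Ks}$ for infinitely many $N$. Conditioning gives $\nu_N\le e^{Ks}\mu_N$ with $u_N\to u$ along a subsequence. By the first statement, the rescaled labelling $\ell_{\ln N}$ has perimeter at most some $a(K)$ with high probability. Such labellings form a compact set in $L^1$. After passing to a subsequence and conditioning on an event of probability at least $1/N$, we may assume that the labelling converges to a fixed $w$.

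Let $E\subset\{w=j\}$ have positive measure. By Lemma 3.1, any limit of $\nu_N^E$ is a mixture of phases. By the second statement, it gives the event $\{\ell_b\ne j\}$ probability at most $2^{-b}/|E|$ for every $b$. By (7.1), $j$ is the index of a phase and the limit is $\mu^j$. So $u$ has mean $e_j$ on $E$. Hence $u=w$, which is a partition of perimeter at most $a(K)$. ♦

Because of the factor $e^{Cs}$, it is enough to check (c) for even $N$.

*The Ising model in $d\ge3$ with $\beta>\beta_c$.* There are exactly two phases [Bo3], and they are factors of i.i.d. fields [HJL]. Condition (B) does not depend on boundary conditions. It is contained in the large deviation principle of [CP1], whose assumptions hold for all $\beta>\beta_c$ by [Bo2, Bo3].

*Nearest neighbour models at low temperature.* Take the energy
$$\beta\sum_{x\sim y}J(\sigma_x,\sigma_y)+\sum_xh(\sigma_x).$$
Here $J$ is symmetric, zero on the diagonal and positive off it, $|h|\le1$, and $\beta$ is large. By Pirogov–Sinai theory [Z], the phases are the stable ones among the perturbations of the constant configurations. The external contours of such a phase are those of a contour model with exponentially small weights. This model is a factor of an i.i.d. field by the construction of [FFG]. Filling the interiors of the external contours independently gives (A). For $\ell$ take the common value of the spins in the unit cube, or 0 if they are not all equal. Then (c) is the chessboard estimate for reflections through sites [FV, Chapter 10].

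*The Potts model with many colours at its transition point.* The phases are the ordered ones and one disordered phase [Mt]. They are obtained by colouring the wired and the free random cluster measures, which are factors of i.i.d. fields [HJL]. Give a unit cube the label of a colour if it is monochromatic, the disordered label if no two adjacent spins in it agree, and 0 otherwise. Then (c) is the chessboard estimate of [KS]. If $V$ is a multiple of $\Phi$, Theorem 1.3 describes supercooling and superheating.

## References

[AB] L. Ambrosio and A. Braides, "Functionals defined on partitions in sets of finite perimeter I, II", J. Math. Pures Appl. **69** (1990).

[AFP] L. Ambrosio, N. Fusco and D. Pallara, "Functions of bounded variation and free discontinuity problems", Oxford University Press, 2000.

[BCT] C. Borgs, J.T. Chayes and P. Tetali, "Tight bounds for mixing of the Swendsen–Wang algorithm at the Potts transition point", Probab. Theory Relat. Fields **152** (2012).

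[BEGK] A. Bovier, M. Eckhoff, V. Gayrard and M. Klein, "Metastability and low lying spectra in reversible Markov chains", Commun. Math. Phys. **228** (2002).

[BGW] T. Bodineau, B. Graham and M. Wouts, "Metastability in the dilute Ising model", Probab. Theory Relat. Fields **157** (2013).

[BIV] T. Bodineau, D. Ioffe and Y. Velenik, "Rigorous probabilistic analysis of equilibrium crystal shapes", J. Math. Phys. **41** (2000).

[BM] A. Bovier and F. Manzo, "Metastability in Glauber dynamics in the low-temperature limit: beyond exponential asymptotics", J. Stat. Phys. **107** (2002).

[Bo1] T. Bodineau, "The Wulff construction in three and more dimensions", Commun. Math. Phys. **207** (1999).

[Bo2] T. Bodineau, "Slab percolation for the Ising model", Probab. Theory Relat. Fields **132** (2005).

[Bo3] T. Bodineau, "Translation invariant Gibbs states for the Ising model", Probab. Theory Relat. Fields **135** (2006).

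[BP] T. Bodineau and E. Presutti, "Surface tension and Wulff shape for a lattice model without spin flip symmetry", Ann. Henri Poincaré **4** (2003).

[CGMS] F. Cesi, G. Guadagni, F. Martinelli and R.H. Schonmann, "On the two-dimensional stochastic Ising model in the phase coexistence region near the critical point", J. Stat. Phys. **85** (1996).

[CP1] R. Cerf and Á. Pisztora, "On the Wulff crystal in the Ising model", Ann. Probab. **28** (2000).

[CP2] R. Cerf and Á. Pisztora, "Phase coexistence in Ising, Potts and percolation models", Ann. Inst. H. Poincaré Probab. Statist. **37** (2001).

[DKS] R.L. Dobrushin, R. Kotecký and S. Shlosman, "Wulff construction: a global shape from local interaction", American Mathematical Society, 1992.

[FFG] R. Fernández, P.A. Ferrari and N.L. Garcia, "Loss network representation of Peierls contours", Ann. Probab. **29** (2001).

[FV] S. Friedli and Y. Velenik, "Statistical mechanics of lattice systems", Cambridge University Press, 2017.

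[GG] S. Ganguly and R. Gheissari, "Polynomial mixing for 2D Ising with plus boundary conditions", arXiv:2611.31180 (2026).

[GMV] A. Gaudillière, P. Milanesi and M.E. Vares, "Asymptotic exponential law for the transition time to equilibrium of the metastable kinetic Ising model with vanishing magnetic field", J. Stat. Phys. **179** (2020).

[HJL] O. Häggström, J. Jonasson and R. Lyons, "Coupling and Bernoullicity in random-cluster and Potts models", Bernoulli **8** (2002).

[HS] R. Holley and D. Stroock, "Simulated annealing via Sobolev inequalities", Commun. Math. Phys. **115** (1988).

[Ke] H. Kesten, "Aspects of first passage percolation", Lecture Notes in Math. **1180**, Springer, 1986.

[KS] R. Kotecký and S. Shlosman, "First-order phase transitions in large entropy lattice models", Commun. Math. Phys. **83** (1982).

[Ma1] F. Martinelli, "On the two-dimensional dynamical Ising model in the phase coexistence region", J. Stat. Phys. **76** (1994).

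[Ma2] F. Martinelli, "Lectures on Glauber dynamics for discrete spin models", Lecture Notes in Math. **1717**, Springer, 1999.

[Mg] F. Maggi, "Sets of finite perimeter and geometric variational problems", Cambridge University Press, 2012.

[Mr] K. Marton, "Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration", Ann. Probab. **24** (1996).

[Mt] D.H. Martirosian, "Translation invariant Gibbs states in the $q$-state Potts model", Commun. Math. Phys. **105** (1986).

[O] D.S. Ornstein, "Ergodic theory, randomness, and dynamical systems", Yale University Press, 1974.

[SS] R.H. Schonmann and S. Shlosman, "Wulff droplets and the metastable relaxation of kinetic Ising models", Commun. Math. Phys. **194** (1998).

[T] L.E. Thomas, "Bound on the mass gap for finite volume stochastic Ising models at low temperature", Commun. Math. Phys. **126** (1989).

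[Z] M. Zahradník, "An alternate version of Pirogov–Sinai theory", Commun. Math. Phys. **93** (1984).
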